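\documentclass[11pt, letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath, amsthm, amssymb, hyperref}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{open}[theorem]{Open Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\eps}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator*{\EE}{\mathbb{E}}
\DeclareMathOperator{\agr}{agr}
\DeclareMathOperator{\aHom}{aHom}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\core}{core}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
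\DeclareMathOperator{\err}{err}

\begin{document}
\title{A Goldreich--Levin Theorem for All Finite Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study local list-decoding of homomorphisms: given oracle access to $f:G\to H$, find all affine homomorphisms that agree with $f$ on a prescribed fraction of $G$. Let $\lambda(G)$ be the largest density of a proper subgroup of the finite group $G$.

Our main result solves this problem at agreement $\lambda(G)+\eps$ in time $\poly(\log|G|,1/\eps)$, for every finite black-box group $G$ and every black-box group $H$. The number of solutions is $\poly(1/\eps)$, uniformly in both groups. The threshold $\lambda(G)$ cannot be lowered in this generality.

It follows that the code of homomorphisms $G\to S_m$ can be efficiently list-decoded up to its minimum distance for every finite group $G$ and every $m\ne1/\lambda(G)$. Babai, Black, and Wuu obtained this for $G=A_n$ and $m<2^{n-1}/\sqrt n$, using Wuu's algorithm for homomorphism extension. Our decoder solves no extension problem. It rests on a bound for the fixed spaces of random subgroups in irreducible representations.
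\end{abstract}

\section{Introduction}

The Goldreich--Levin algorithm finds the linear functions $\mathbb Z_2^n\to\mathbb Z_2$ that agree with a given function noticeably more than half the time. We prove the corresponding statement for homomorphisms from any finite group to any group. The role of $1/2$ is played by the largest density of a proper subgroup of the domain.

\subsection{Connection to homomorphism extension}

The affine homomorphisms $G\to H$ form an error-correcting code. After Goldreich and Levin~\cite{GL89}, efficient local list-decoders reaching the minimum distance were found for abelian groups~\cite{GKS06,DGKS08}, and for supersolvable domain and nilpotent codomain~\cite{GS14}. Babai, Black, and Wuu~\cite{BBW18} treated abelian domain with arbitrary codomain, and $A_n\to S_m$ with $m<2^{n-1}/\sqrt n$. They also gave list-size bounds, and decoders that return partial maps, for domains with ``shallow random generation.'' These methods need either a series with cyclic factors, or the property that a few random elements generate a subgroup near the top of the subgroup lattice. A general finite group has neither.

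A further difficulty appears when $f$ agrees with a codeword only inside a proper subgroup. The decoder must then extend a homomorphism from that subgroup. Wuu~\cite{Wuu18} solved this extension problem in the case needed for $A_n\to S_m$, and singled it out as a principal obstacle to decoding over other groups \cite[Remark~10.2]{Wuu18}. We show that once the agreement is too large to fit in a coset of a proper subgroup, no obstacle remains, whatever the groups are.

\subsection{Definitions and results}

Throughout, $G$ is a nontrivial finite group, $H$ is any group, and $0<\eps\le1/2$.

\begin{definition}[Homomorphism code]
An \textbf{affine homomorphism} is a map $\vf(g)=h\psi(g)$, where $h\in H$ and $\psi:G\to H$ is a homomorphism. These maps form the code $\aHom(G,H)$. We write $\agr(f,\vf)$ for the fraction of $G$ on which $f=\vf$, and $\Lambda_{G,H}$ for the largest agreement of two distinct codewords. Let $\mu(G)$ be the least index of a proper subgroup of $G$, and let $\lambda(G)=1/\mu(G)$.
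\end{definition}

Two distinct codewords agree either nowhere or on a coset of a proper subgroup, so $\Lambda_{G,H}\le\lambda(G)$. Decoding \textbf{up to the minimum distance} means finding all codewords with agreement at least $\Lambda_{G,H}+\eps$.

\begin{definition}[Access]
Both groups are \textbf{black-box groups}: we have oracles for products, inverses and equality. We are given generators $g_1,\dots,g_s$ of $G$, a number $r\ge\max\{2,s,\log_2|G|\}$, and an oracle for $f:G\to H$. Cost counts oracle calls and bit operations. The codeword $h\psi$ is represented by $h$ and the values of $\psi$ on a generating set of $G$ chosen by the algorithm.
\end{definition}

\begin{theorem}[Main]\label{thm:main}
There is a randomized algorithm that, given $G,H,f$ and numbers $\rho,\eps$ with $\rho\ge\lambda(G)+\eps$, runs at cost $\poly(r/\eps)$ and outputs a list with the following property. With probability at least $3/4$, the list contains every $\vf\in\aHom(G,H)$ with $\agr(f,\vf)\ge\rho$.

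If $G$ is a permutation group, we can also require in this event that all entries be distinct codewords with agreement at least $\rho-\eps/2$.
\end{theorem}

\begin{theorem}[List size]\label{thm:list}
For every $f:G\to H$, at most $\eps^{-O(1)}$ codewords have agreement at least $\lambda(G)+\eps$ with $f$.
\end{theorem}

All implied constants in this paper are absolute.

\begin{corollary}[Permutation representations]\label{cor:sym}
Let $G\le S_n$ and $m\neq\mu(G)$. Then $\aHom(G,S_m)$ can be locally list-decoded up to the minimum distance in time $\poly(n,m,1/\eps)$, with lists of size $\poly(1/\eps)$.
\end{corollary}

For $G=A_n$ the excluded case $m=n$ is covered by~\cite{BBW18}, so no restriction on $m$ remains. For this one family, the case $m>n$ could also be deduced from the partial-map decoder of~\cite{BBW18}, after noticing that $\Lambda_{A_n,S_m}=1/n$.

\begin{remark}[Scope]
Theorems~\ref{thm:main} and~\ref{thm:list} reach the minimum distance whenever $H$ contains a copy of $S_{\mu(G)+1}$. For other codomains $\Lambda_{G,H}$ can be smaller than $\lambda(G)$, and the theorems say nothing about agreement between the two. Section~\ref{sec:codomains} shows that neither theorem holds at agreement $\lambda(G)$. It also explains how to recover the decoding radii known for abelian and supersolvable domains.
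\end{remark}

The following group-theoretic statement drives the algorithm.

\begin{theorem}[Fixed spaces]\label{thm:fixed}
Let $\mu\le\mu(G)$, and let $\pi$ be a nontrivial irreducible complex representation of $G$. Then $G$ has a quotient $Q$, generated by five elements, such that every subgroup mapping onto $Q$ fixes a subspace of dimension $O(\mu^{-1/4}\dim\pi)$.
\end{theorem}

Our proofs use consequences of the classification of finite simple groups. They are stated in Section~\ref{sec:background}.

\begin{open}
Can Theorem~\ref{thm:main} be proved without the classification?
\end{open}

\subsection{Methods}

The outline is that of Rackoff's version of the Goldreich--Levin algorithm (see~\cite[Section~2.5]{Gol01}). We guess $\psi$ on a few random elements, which determines it on the subgroup $S$ they generate, and we use cosets of $S$ to sample $f$. Three things change for general groups. Below, $\mu$ is roughly $\min\{\mu(G),1/\eps\}$.

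First, a guess is right with probability only $\mu^{-O(1)}$, so we can afford only about $\log(r/\eps)/\log\mu$ guesses. Each generator of $S$ must therefore reduce the sampling error by a power of $\mu$, while Rackoff's argument gives a factor of $2$. Theorem~\ref{thm:fixed} supplies the larger gain (Section~\ref{sec:samplers}).

Second, that gain needs uniformly random generators, but $f$ is reliable only on the agreement set. We use a \emph{random descent}, repeatedly replacing a subgroup by one generated by a few of its random elements. This removes subgroups of small index while preserving the quotients in Theorem~\ref{thm:fixed}. The resulting subgroups can be generated from the agreement set (Section~\ref{sec:dense}), and they let us guess $\psi$ at any point (Section~\ref{sec:guess}).

Third, sampling determines $\psi(g)$ only up to a subgroup of $H$ of order less than $\mu$. We reduce this ambiguity to a central one, and cancel it with commutators and powers (Section~\ref{sec:decoder}).

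Theorem~\ref{thm:list} is proved separately in Section~\ref{sec:list}. It combines the Johnson bound with isolation by random points, two devices that have counterparts in~\cite{BBW18}, and a new argument with characters.

\section{Preliminaries}

\subsection{Notation}

The \textbf{density} of a subset $A$ of a finite group $X$ is $|A|/|X|$. Cosets are left cosets, and $\core(M)$ is the largest normal subgroup of the ambient group contained in $M$.

For $v:G\to\mathbb C^m$ let $\|v\|^2=\EE_y|v(y)|^2$. For $K\le G$ let $(P_Kv)(y)=\EE_{k\in K}v(yk)$. This is the orthogonal projection onto the $K$-invariant vectors of the right regular action, so $P_L=P_LP_K$ when $K\le L$. We write $v_\pi$ for the $\pi$-isotypic component of $v$.

\subsection{Groups without subgroups of small index}

\begin{definition}
Let $\kappa>1$. A finite group is \textbf{$\kappa$-perfect} if it has no proper subgroup of index less than $\kappa$. Equivalently, each of its actions on fewer than $\kappa$ points is trivial.
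\end{definition}

Quotients of $\kappa$-perfect groups are $\kappa$-perfect, and so are groups generated by $\kappa$-perfect subgroups. Hence every finite group $X$ has a largest $\kappa$-perfect subgroup $O_\kappa(X)$, which is characteristic. We call $X$ \textbf{$\kappa$-small} if $O_\kappa(X)=1$. For example, $S_n$ is $\kappa$-small when $n<\kappa$.

\begin{lemma}\label{lem:basic}
\begin{enumerate}[(a)]
\item If $|X:L|<\kappa$, then $O_\kappa(X)=O_\kappa(L)$.
\item A surjection $X\to Y$ maps $O_\kappa(X)$ onto $O_\kappa(Y)$. Hence $X/O_\kappa(X)$ is $\kappa$-small, and so is every section of a $\kappa$-small group.
\item Let $X$ be $\kappa$-perfect and $M$ a maximal subgroup. Suppose $D\le M$ is normal in $X$ and $M/D$ is $\kappa$-small. Then $X/\core(M)$ is simple, and $\core(M)/D$ is the largest $\kappa$-small normal subgroup of $X/D$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) $O_\kappa(X)$ acts trivially on the cosets of $L$, so it lies in $L$.

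(b) The image of $O_\kappa(X)$ lies in $O_\kappa(Y)$. Conversely, let $U\le X$ be minimal with image $O_\kappa(Y)$. A subgroup of index less than $\kappa$ in $U$ has the same image, so $U$ is $\kappa$-perfect.

(c) Let $N$ be a minimal normal subgroup of $P=X/\core(M)$. It is transitive on the cosets of $M$, so $P/N$ is a quotient of $M/D$. Thus $P/N$ is both $\kappa$-small and $\kappa$-perfect, hence trivial, and $P$ is simple. As $P$ is not $\kappa$-small, every $\kappa$-small normal subgroup of $X/D$ has trivial image in $P$. Finally, $\core(M)/D\le M/D$ is $\kappa$-small.
\end{proof}

\begin{assumption}\label{ass}
In proving Theorems~\ref{thm:main} and~\ref{thm:list}, we assume that $G$ is $\mu$-perfect for a known integer $2\le\mu\le2/\eps$, and we look for the codewords with agreement at least $1/\mu+\eps$.
\end{assumption}

This loses nothing. Given $1\ge\rho\ge\lambda(G)+\eps$, the integer $\mu=\lceil1/(\rho-\eps/2)\rceil$ satisfies $2\le\mu\le\min\{\mu(G),\lceil2/\eps\rceil\}$ and $\rho\ge1/\mu+\eps/2$. Now rename $\eps/2$ as $\eps$.

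\subsection{Counting maximal subgroups}

Let $b$ be the constant in Pyber's bound (Fact~\ref{f:pyber}). The next lemma is essentially Lubotzky's~\cite{Lub02}.

\begin{lemma}\label{lem:count}
A $d$-generated group $X$ of order at most $2^r$ has at most $2r^2n^{d+b}$ maximal subgroups of index $n$.
\end{lemma}
\begin{proof}
Up to $X$-isomorphism there are at most $r$ chief factors. If $X/\core(M)$ has abelian socle, then $M$ is the zero set of a $1$-cocycle from $X$ to a chief factor of order $n$. There are at most $rn^d$ such cocycles. Otherwise $\core(M)$ is the intersection of the centralizers of one or two chief factors. This leaves at most $r^2$ cores, and at most $n^b$ subgroups for each.
\end{proof}

\begin{corollary}\label{cor:gen}
Let $Q$ be $\mu$-perfect and $5$-generated, of order at most $2^r$. For $d\ge b+7$, the probability that $d$ uniform elements fail to generate $Q$ is at most $\sum_{n\ge\mu}2r^2n^{5+b-d}\le2r^2\mu^{b+7-d}$.
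\end{corollary}

\subsection{Computation in black-box groups}

By Fact~\ref{f:babai}, we can sample a subgroup given by generators, with exponentially small error, and each sample comes with a straight-line program in the generators. We make the error negligible compared with all probabilities below, and treat the samples as uniform. If $\psi$ is known on the generators, evaluating the same program in $H$ gives $\psi$ on the sample.

\section{Generating from a dense set}\label{sec:dense}

We show that a few points of a dense set are likely to lie in no common coset of a maximal subgroup. The main point is that large maximal subgroups overlap very little.

\subsection{Intersections of large maximal subgroups}

\begin{lemma}\label{lem:apart}
There are constants $0<c\le1/12$ and $\kappa_0$ such that the following holds for $\kappa\ge\kappa_0$. If $X$ is $\kappa$-perfect and $M\ne M'$ are maximal subgroups of index at most $\kappa^{1+c}$, then $M\cap M'$ has density at most $\kappa^{-1-c}$.
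\end{lemma}
\begin{proof}
Suppose not. Then $M\cap M'$ has index less than $j=\kappa^c$ in both $M$ and $M'$. We begin as in Wielandt's treatment of subdegrees. By Lemma~\ref{lem:basic}(a),
\[D:=O_j(M)=O_j(M\cap M')=O_j(M')\]
is normal in $\langle M,M'\rangle=X$. By Lemma~\ref{lem:basic}(c), $M$ and $M'$ have the same core, with simple quotient $T$. Pass to $T$. Now $M$ and $M'$ are distinct $j$-small maximal subgroups of $T$. In particular $T$ is nonabelian, and it is not sporadic if $\kappa_0$ is large.

If $T=A_n$, then $n\ge\kappa$, and $M\cong A_{n-1}$ by Fact~\ref{f:jl}. This group is not $j$-small.

Suppose $T$ is classical over $\mathbb F_q$, of dimension $n\ge n_0$, with $n_0$ as in Fact~\ref{f:classical}. Then $\kappa\le q^{2n}$ and $|T:M|\le q^{4n}<|T|^{1/3}$. So $M$ has a composition factor that is $q^{n/6}$-perfect. As $q^{n/6}\ge\kappa^{1/12}\ge j$, again $M$ is not $j$-small.

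Otherwise $T$ is of Lie type and bounded rank. The set $B=M\cup M'$ generates $T$. Each of $MM'$ and $M'M$ is a union of at most $j$ cosets of its second factor, so $|B^3|\le8j^2|B|$. Since $|B|\le2|T|/\kappa$, we have $B^3\ne T$ for large $\kappa$. Fact~\ref{f:product} therefore gives $8j^2\ge c'|B|^\alpha$ for absolute constants $c',\alpha>0$. A Sylow subgroup in the defining characteristic has index at most $|T|^{2/3}$, so $|T|\ge\kappa^{3/2}$ and $|B|\ge\kappa^{1/4}$. This is a contradiction if $c<\alpha/8$ and $\kappa_0$ is large.
\end{proof}

\subsection{Escaping from cosets}

\begin{lemma}[Escape]\label{lem:escape}
There is a constant $0<\gamma<1/2$ with the following property. Let $\mu\ge2$ be an integer, let $X$ be $\mu^{1-\gamma}$-perfect, and let $A\subseteq X$ have density $\rho\ge\max\{1/\mu,\eps\}$. Let $\cM$ be a family of maximal subgroups with at most $Rn^d$ members of each index $n$, where $R,d\ge1$. Assume that $A\setminus\Gamma$ has density at least $\eps$ for every coset $\Gamma$ of a member of $\cM$.

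Then for some $t=O(d+\log_\mu R)$, depending only on $d,R,\mu$, uniform elements $x_0,\dots,x_t\in X$ satisfy the following with probability at least $\eps\mu^{-t}/4$: they all lie in $A$, and they lie in no common coset of a member of $\cM$.
\end{lemma}
\begin{proof}
Fix $\mu_0\ge\kappa_0^2$ with $9\mu_0^{-3c/5}\le1$. Then fix $0<\gamma\le c/10$ so small that $\mu_0^{-\gamma}>1-1/(4\mu_0)$. Let $\nu$ be the uniform measure on $A$. A coset $\Gamma$ of index $n$ has $\nu(\Gamma)\le\mu/n$. Call a coset of a member of $\cM$ \emph{heavy} if $\nu(\Gamma)>\mu^{-\gamma}$.

We claim that at least half of the points of $A$ lie in at most one heavy coset.

Suppose $\mu\le\mu_0$. Then $\mu^{1-\gamma}>\mu-1$, so $X$ is $\mu$-perfect. Two distinct cosets of maximal subgroups meet in density at most $1/(2\mu)$, hence in $\nu$-measure at most $1/2$. Heavy cosets have $\nu$-measure more than $3/4$, so there is at most one.

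Suppose $\mu>\mu_0$, and put $\kappa=\mu^{1-\gamma}\ge\kappa_0$. Heavy cosets have index at most $\mu^{1+\gamma}\le\kappa^{1+c}$. By Lemma~\ref{lem:apart}, two distinct heavy cosets meet in $\nu$-measure at most $\mu\kappa^{-1-c}\le\xi:=\mu^{-4c/5}$. Let $\ell=\lceil2\mu^\gamma\rceil\le3\mu^\gamma$, so that $\ell^2\xi\le1$. A union of $\ell$ heavy cosets would have measure at least $2-\ell^2\xi/2>1$. So there are fewer than $\ell$, and the points lying in two of them have measure at most $\ell^2\xi/2\le1/2$. This proves the claim.

With probability at least $\rho/2$, the point $x_0$ lies in $A$ and in at most one heavy coset. Then with probability at least $\eps$, the point $x_1$ lies in $A$ and outside that coset. With probability $\rho^{t-1}$ the remaining points lie in $A$. Condition on all this. The probability that $x_2,\dots,x_t$ all lie in some coset $x_0M$ that is not heavy, with $M\in\cM$, is at most
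\[\sum_nRn^d\min\{\mu^{-\gamma},\mu/n\}^{t-1}\le R\sum_nn^{d-\gamma(t-1)/2}.\]
(Treat $n\le\mu^2$ and $n>\mu^2$ separately.) The sums run over $n\ge\max\{2,\sqrt\mu\}$. So the bound is at most $1/2$ once $\gamma(t-1)/2\ge d+2+2\log_\mu(2R)$. The total probability is at least $\eps\rho^t/4$.
\end{proof}

We keep this $\gamma$ for the rest of the paper.

\section{The list size}\label{sec:list}

We first show that the subgroups of index less than $\mu^2$ that fix a vector in a given representation are covered by few maximal subgroups.

\begin{lemma}\label{lem:cores}
Let $G$ be $\mu$-perfect and $\pi$ a nontrivial irreducible representation. There is a set of at most $(\dim\pi)^2$ normal subgroups with the following property. Every $K\le G$ of index less than $\mu^2$ that fixes a nonzero vector of $\pi$ lies in a maximal subgroup whose core belongs to this set.
\end{lemma}
\begin{proof}
The subgroup $K\ker\pi$ fixes a nonzero vector, so it lies in a maximal subgroup $M$.

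If $\pi|_M$ is reducible, then $M$ fixes a nonzero vector in a nontrivial irreducible constituent $\pi'$ of $\pi\otimes\bar\pi$. The normal subgroup $\core(M)$ fixes this vector, so it lies in $\ker\pi'$. Also $M\ker\pi'\ne G$, so $\ker\pi'\le M$. Hence $\core(M)=\ker\pi'$, and there are fewer than $(\dim\pi)^2$ choices.

If $\pi|_M$ is irreducible, then it occurs in the permutation representation of $M$ on the cosets of $K$. There are fewer than $\mu$ such cosets, so $M/\ker\pi$ is $\mu$-small. By Lemma~\ref{lem:basic}(c), $\core(M)$ is determined by $\pi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:list}]
We use Assumption~\ref{ass}. Let $\vf_1,\dots,\vf_L$ be distinct codewords, and choose sets $A_i$ of density $\rho=1/\mu+\eps$ on which $f=\vf_i$. We may increase $\eps$ to make $\rho|G|$ an integer, since a bound that is polynomial in $\mu$ and $1/\eps$ suffices.

Call $i\ne j$ \emph{adjacent} if $A_i\cap A_j$ has density more than $\rho(\rho-\eps/2)$. If $\ell$ indices are pairwise nonadjacent, then Cauchy--Schwarz applied to the sum of their indicator functions gives $\ell^2\rho^2\le\ell\rho+\ell^2\rho(\rho-\eps/2)$. So $\ell\le2/\eps$.

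Let $v=1_{A_i}-\rho$. Call a nontrivial irreducible $\pi$ \emph{large for $i$} if $\dim\pi<\mu^2$ and $\|v_\pi\|^2\ge\eps^2/(4\mu^4)$. There are at most $4\mu^4/\eps^2$ of these. Let $\cM_i$ consist of the maximal subgroups whose core is supplied by Lemma~\ref{lem:cores} for some large $\pi$. By Fact~\ref{f:pyber}, $\cM_i$ has at most $Rn^b$ members of index $n$, where $R=4\mu^8/\eps^2$.

Suppose $j$ is adjacent to $i$. Then $\vf_i$ and $\vf_j$ agree exactly on a coset $\Gamma\supseteq A_i\cap A_j$ of a proper subgroup $K$. We claim that $K$ lies in a member of $\cM_i$. The density of $K$ is more than $\mu^{-2}$ and at most $1/\mu$. The fraction of $\Gamma$ that lies in $A_i$ is therefore at least $\mu\rho(1/\mu+\eps/2)\ge\rho+\eps/2$. Hence $\|P_Kv\|^2\ge\eps^2/(4\mu^2)$. Only representations with a nonzero $K$-fixed vector contribute to $P_Kv$. These are constituents of the permutation representation on $G/K$, so their number and their dimensions are less than $\mu^2$. One of them is thus large for $i$, and Lemma~\ref{lem:cores} proves the claim.

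Choose uniform $x_0,\dots,x_t$ as in Lemma~\ref{lem:escape}. Say that $i$ is \emph{selected} if these points lie in $A_i$ and in no common coset of a member of $\cM_i$. Each $i$ is selected with probability at least $\eps\mu^{-t}/4$, and $\mu^t=(\mu R)^{O(1)}$. By the claim, no two selected indices are adjacent. Taking expectations gives $L\eps\mu^{-t}/4\le2/\eps$.
\end{proof}

\section{Random subgroups as samplers}\label{sec:samplers}

\subsection{Fixed spaces}

Write $\delta_\pi(U)$ for the dimension of the $U$-fixed space of $\pi$, divided by $\dim\pi$. Thus $\delta_\pi(U)=\EE_{u\in U}\tr\pi(u)/\dim\pi$.

\begin{lemma}\label{lem:two}
Let $U$ be $\mu$-perfect.
\begin{enumerate}[(a)]
\item Suppose $U$ acts nontrivially on a finite set $I$. Let $\ell(u)$ be $|I|$ minus the number of cycles of $u$. Then $\EE_u2^{-\ell(u)}\le2/\mu+2^{-\mu/4}$.
\item Suppose $U$ acts affinely on a finite $\mathbb F_p$-space $V$, with nontrivial linear part. Then $U$ has at most $2|V|/\mu$ orbits.
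\end{enumerate}
\end{lemma}
\begin{proof}
(a) Some orbit has at least $\mu$ points, and a random $u$ fixes one point of it on average. With probability at least $1-2/\mu$, then, $u$ moves at least $\mu/2$ points, and so $\ell(u)\ge\mu/4$.

(b) Let $V_0<V$ be the fixed space of the linear part. If $|V:V_0|<\mu$, the linear part acts trivially on $V/V_0$ as well as on $V_0$. It is then a nontrivial elementary abelian $p$-group with $p<\mu$, which is impossible. So $U$ has at most $|V|/\mu$ fixed points. All other orbits have size at least $\mu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
We may assume that $\mu>1$ and that $\pi$ is faithful and unitary. By Lemma~\ref{lem:basic}(b) we may replace $U$ by $O_\mu(U)$, so $U$ is $\mu$-perfect. Whenever $G$ acts nontrivially on a set, we can force $U$ to act nontrivially too, by taking $Q$ to be a simple quotient of the induced group. Simple groups are $5$-generated by Fact~\ref{f:three}.

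\emph{Case 1: $\pi$ is imprimitive.} Choose a decomposition into the fewest possible (at least two) subspaces permuted by $G$. Then $G$ induces a primitive group $P$ on the set $\Omega$ of summands. Let $F(u)$ be the fraction of $\Omega$ fixed by $u$. Then $\delta_\pi(U)\le\EE_uF(u)$, which is the number of $U$-orbits divided by $|\Omega|$. We go through the types in Fact~\ref{f:ons}.

If $P$ is $5$-generated, take $Q=P$. Then $\delta_\pi(U)\le1/|\Omega|\le1/\mu$. This covers groups of prime order and almost simple groups. It also covers diagonal type when $P$ normalizes each simple factor of the socle. Indeed, each factor is then transitive, so there are exactly two, and the quotient of $P$ by one of them is almost simple.

If $P$ is affine and not of prime order, use Lemma~\ref{lem:two}(b).

In the remaining cases $P$ acts nontrivially on a set $I$, and we claim that $F(u)\le2^{1-\ell(u)}$. Lemma~\ref{lem:two}(a) then finishes Case~1.
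\begin{itemize}
\item In product type, $I$ is the set of coordinates. A fixed point of $u$ is determined by one coordinate in each cycle.
\item If the socle $T^I$ is regular and $u$ has a fixed point, then the fixed points correspond to the elements of $T^I$ centralized by $u$. So $F(u)\le|T|^{-\ell(u)}$.
\item In diagonal type, suppose $u$ fixes a point. Identify $\Omega$ with the cosets of its stabilizer $\Delta\cong T$ in the socle $T^I$. For each $a\in\Delta$, the equation $x^u=xa$ has at most $|T|^{|I|-\ell(u)}$ solutions in $T^I$. So $F(u)\le\min\{1,|T|^{1-\ell(u)}\}$.
\end{itemize}

\emph{Case 2: $\pi$ is primitive.} If $G$ is abelian, then $\dim\pi=1$, and every nontrivial $U$ has $\delta_\pi(U)=0$. Otherwise let $Z$ be the center of $G$, which consists of scalars, and let $N/Z$ be a minimal normal subgroup of $G/Z$. By Clifford theory $\pi|_N$ is a multiple of an irreducible representation $W$. In particular $N$ is nonabelian. Moreover $\pi(g)=a(g)\otimes a'(g)$ for unitary operators $a(g)$ and $a'(g)$, the first acting on $W$. Hence
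\[\delta_\pi(U)\le\EE_u\frac{|\tr a(u)|}{\dim W}.\]
Note that $|\tr a(u)|^2$ is the trace of conjugation by $u$ on $\End(W)$.

Suppose $V=N/Z$ is elementary abelian. By minimality $Z(N)=Z$, so the character of $W$ vanishes on $N\setminus Z$. A transversal for $Z$ in $N$ therefore gives an orthogonal basis of $\End(W)$. Conjugation permutes this basis up to roots of unity, so $|\tr a(u)|^2\le|C_V(u)|$, while $(\dim W)^2=|V|$. Since $V$ is a noncyclic chief factor, $G$ acts nontrivially on it. Lemma~\ref{lem:two}(b) gives $\delta_\pi(U)\le(2/\mu)^{1/2}$.

Suppose $N/Z=T^I$ with $T$ nonabelian simple. Then $N$ is a central product of $Z$ and quasisimple groups indexed by $I$. So $\End(W)=\bigotimes_{i\in I}\End(W_i)$, where the $W_i$ have a common dimension at least $2$, and $G$ permutes the factors transitively. Each cycle of $u$ on $I$ contributes a factor of modulus at most $(\dim W_i)^2$ to the trace on $\End(W)$. Hence $|\tr a(u)|/\dim W\le2^{-\ell(u)}$. If $|I|\ge2$, use Lemma~\ref{lem:two}(a).

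If $|I|=1$, take the almost simple group $Q=G/C_G(N/Z)$. Since $N=N'Z$, we have $C_G(N/Z)=C_G(N)$, so the action on $\End(W)$ is a faithful action of $Q$. Its only fixed vectors are the scalars. Thus $\EE_u|\tr a(u)|^2=1$ and $\delta_\pi(U)\le1/\dim W$. Finally, Fact~\ref{f:np} gives $\mu\le c_0(\dim W)^4$.
\end{proof}

Fix a constant $\mu_1\ge400$ such that, for $\mu>\mu_1$, Theorem~\ref{thm:fixed} gives $\delta_\pi(U)\le\mu^{-1/5}$.

\subsection{Sampling}

In the rest of this section $G$ is $\mu$-perfect and $v:G\to\mathbb C^m$ has mean zero.

\begin{lemma}\label{lem:conj}
Let $\mu>\mu_1$. Let $K$ be a random subgroup of $G$ that maps onto each fixed $5$-generated quotient with probability at least $1-\eta$. Let $x_1,\dots,x_j$ be uniform and independent of $K$, and let $S=\langle K^{x_1},\dots,K^{x_j}\rangle$. Then $\EE\|P_Sv\|^2\le(\eta+\mu^{-j/5})\|v\|^2$.
\end{lemma}
\begin{proof}
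By Schur's lemma, $\EE_xP_{K^x}$ acts on the $\pi$-isotypic component as the scalar $\delta_\pi(K)$. For fixed $K$ we therefore have
\[\EE\|P_Sv\|^2\le\EE\|P_{K^{x_j}}\cdots P_{K^{x_1}}v\|^2=\sum_{\pi\neq1}\delta_\pi(K)^j\|v_\pi\|^2 .\]
Now average over $K$ and apply Theorem~\ref{thm:fixed} to each $\pi$.
\end{proof}

\begin{proposition}[Samplers]\label{prop:sampler}
Let $0<\eta<1$. For some $t=O(1+\log_\mu(r/\eta))$, the subgroup $S$ generated by $t$ uniform elements satisfies $\EE\|P_Sv\|^2\le\eta\|v\|^2$.
\end{proposition}
\begin{proof}
If $\mu>\mu_1$, use some of the elements to generate $K$ and the others as the $x_i$. Then apply Corollary~\ref{cor:gen} and Lemma~\ref{lem:conj}. If $\mu\le\mu_1$, Rackoff's argument suffices. Averaging $v$ with its translate by a uniform element halves $\|v\|^2$ in expectation, so $\EE\|P_Sv\|^2\le2^{-t}\|v\|^2$.
\end{proof}

\subsection{Random descent}

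A random subgroup of a $\mu$-perfect group may have many subgroups of very small index. We remove them without ever finding them.

\begin{lemma}[Descent]\label{lem:descent}
Let $\mu>\mu_1$. At cost $\poly(r,\mu)$ we can produce $d=O(1+\log_\mu r)$ generators of a random subgroup $K\le G$ such that
\begin{enumerate}[(a)]
\item $K$ is $\mu^{1-\gamma}$-perfect with probability at least $1-\mu^{-2}$, and
\item $K$ maps onto each fixed $5$-generated quotient of $G$ with probability at least $1-\mu^{-2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $d=\lceil(b+11+\log_\mu(4r^3))/\gamma\rceil$ and $J=\lceil r\mu^{2+(1-\gamma)d}\rceil$. Note that $J=\poly(r,\mu)$. Put $K_0=G$, and let $K_{i+1}$ be generated by $d$ uniform elements of $K_i$. Output $K_i$ for a uniform $i\in\{1,\dots,J\}$.

If $K_i$ is not $\mu^{1-\gamma}$-perfect, then $K_{i+1}\ne K_i$ with probability at least $\mu^{-(1-\gamma)d}$. The chain can drop at most $r$ times. So the expected number of such $i$ is at most $r\mu^{(1-\gamma)d}$, which proves (a).

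As long as $K_i$ maps onto $Q$, its uniform elements have uniform images in $Q$. By Corollary~\ref{cor:gen}, surjectivity is lost within $J$ steps with probability at most $2Jr^2\mu^{b+7-d}\le4r^3\mu^{b+9-\gamma d}\le\mu^{-2}$.
\end{proof}

\section{Guessing a single value}\label{sec:guess}

We work under Assumption~\ref{ass}. Fix a codeword $\vf=h\psi$ whose agreement set $A$ with $f$ has density at least $1/\mu+\eps$. In describing the algorithms we write $\psi(x)$ for a guessed value. We track the probability that all guesses are right.

\begin{proposition}\label{prop:guess}
There is a preprocessing step of cost $\poly(r/\eps)$ that succeeds with probability $(\eps/r)^{O(1)}$. If it succeeds, then for every $g\in G$ we can guess $\psi(g)$, at cost $\poly(r/\eps)$, correctly with probability $\mu^{-O(1)}$.
\end{proposition}

The proof occupies this section.

\subsection{Enlarging the agreement set}

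Suppose we know $\psi$ on a list $Y$ of elements that contains $1$, and put $B=AY$. Define $\tilde f(x)=f(xy^{-1})\psi(y)$, where $y$ is drawn from $Y$ afresh at each call. For $x\in B$ we have $\tilde f(x)=\vf(x)$ with probability at least $1/|Y|$.

Start with $Y=(1)$. In one \emph{round}, choose uniform $a,a'\in G$ and put $g=a^{-1}a'$. Guess $\psi(g)=\tilde f(a)^{-1}\tilde f(a')$, and append $Yg$ to $Y$. This replaces $B$ by $B\cup Bg$. The next lemma adapts Freiman's argument for sets of small doubling.

\begin{lemma}\label{lem:widen}
Let $B$ have density $\beta\ge1/\mu+\eps$. With probability at least $\eps^2/10$, we have $a,a'\in B$ and the density of $B\cup Bg$ is at least $\min\{0.9,\,1.05\beta\}$.
\end{lemma}
\begin{proof}
We may assume $\beta<0.9$. Let $\Sigma_i=\{g:|Bg\setminus B|<i|B|/20\}$ and $\Sigma=\Sigma_1$. These sets are symmetric and contain $1$, and $\Sigma_i\Sigma_j\subseteq\Sigma_{i+j}$. Since $\sum_g|Bg\cap B|=|B|^2$, we have $|\Sigma_2|\le|B|/0.9<|G|$ and $|\Sigma_4|\le1.25|B|$.

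Suppose $|\Sigma|\ge0.9|B|$. For $g\in\Sigma^3$, the sets $g\Sigma$ and $\Sigma$ both lie in $\Sigma_4$, so they meet, and $g\in\Sigma^2$. Hence $\Sigma^2$ is a subgroup. It is proper, so $|\Sigma|\le|G|/\mu$.

Whether or not $|\Sigma|\ge0.9|B|$, we conclude that $|B|-|\Sigma|\ge\eps|G|/10$. For each $a\in B$, at least that many $a'\in B$ have $a^{-1}a'\notin\Sigma$.
\end{proof}

Run $k=\lceil\log_{1.05}\mu_1\rceil$ rounds; this number is a constant. With probability $\eps^{O(1)}$ all guesses are right and the final set $B$ has density $\beta\ge\min\{0.9,\mu_1/\mu\}$. From now on we assume this, so $\tilde f$ is right with probability at least $2^{-k}$ at each point of $B$.

\subsection{Learning $\psi$ on a coarse sampler}

\begin{lemma}\label{lem:coarse}
At cost $\poly(r/\eps)$ and with probability $(\mu r)^{-O(1)}$, we can find generators of a subgroup $U$, and the values of $\psi$ on them, such that
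\begin{equation}\label{eq:coarse}
\Pr_{u\in U}[yu\in B]\ge\beta/2\quad\text{for at least a $0.9$ fraction of all $y\in G$.}
\end{equation}
\end{lemma}
\begin{proof}
If $\mu\le\mu_1$, then $\beta\ge0.9$ and we take $U=1$. So let $\mu>\mu_1$; then $\beta\ge4/\mu$. Take $K$ from Lemma~\ref{lem:descent} and uniform $x_1,\dots,x_{10},z\in G$. Put
\[U=\langle K^{x_1},\dots,K^{x_{10}}\rangle,\qquad O=\langle O_\mu(K)^{x_1},\dots,O_\mu(K)^{x_{10}}\rangle\le U.\]
The subgroup $O$ is used only in the analysis. Let $v=1_B-\beta$. By Lemma~\ref{lem:basic}(b), Lemma~\ref{lem:conj} applies to $O_\mu(K)$. It gives
\[\EE\|P_Ov\|^2\le2\mu^{-2}\beta\le\beta^2/(2\mu).\]
The mean square of $P_Ov$ over $zU$ has the same expectation. By Markov's inequality, with probability at least $1-100/\mu-\mu^{-2}\ge1/2$, all of the following hold:
\[\|P_Ov\|\le\beta/10,\qquad\EE_{u\in U}|(P_Ov)(zu)|^2\le(\beta/10)^2,\qquad U\text{ is $\mu^{1-\gamma}$-perfect.}\]
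Assume they do. Since $\|P_Uv\|\le\|P_Ov\|$, Chebyshev's inequality gives~\eqref{eq:coarse}.

It remains to learn $\psi$ on $U$. Let $A'=\{u\in U:zu\in B\}$, and measure densities in $U$. The density of $A'$ is at least $0.9\beta$. Let $\Gamma$ be a coset of a maximal subgroup $M$ of $U$. If $|U:M|\ge\mu$, then $\Gamma$ has density at most $\beta/4$. If $|U:M|<\mu$, then $M$ contains the $\mu$-perfect group $O$, so $\Gamma$ is a union of cosets of $O$. The density of $A'\cap\Gamma$ is then
\[\EE_{u\in U}1_\Gamma(u)\bigl(\beta+(P_Ov)(zu)\bigr)\le\beta/2+\beta/10.\]
In both cases $A'\setminus\Gamma$ has density at least $0.3\beta\ge1/\mu$.

The group $U$ has $10d$ generators. By Lemma~\ref{lem:count}, we may apply Lemma~\ref{lem:escape} to the family of all its maximal subgroups, with $1/\mu$ in place of $\eps$ and with $t=O(1+\log_\mu r)$. So with probability at least $\mu^{-t-1}/4$, uniform elements $u_0,\dots,u_t\in U$ lie in $A'$ and the elements $u_0^{-1}u_i$ generate $U$. Call $\tilde f$ once at each $zu_i$, and guess $\psi(u_0^{-1}u_i)=\tilde f(zu_0)^{-1}\tilde f(zu_i)$. These guesses are all right with probability at least $2^{-k(t+1)}$. Finally, $\mu^t=(\mu r)^{O(1)}$.
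\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:guess}]
The preprocessing consists of the $k$ rounds and Lemma~\ref{lem:coarse}. To guess $\vf(y)$, return $\tilde f(yu)\psi(u)^{-1}$ for a uniform $u\in U$. If $y$ satisfies the inequality in~\eqref{eq:coarse}, this is right with probability at least $2^{-k-1}/\mu$. To guess $\psi(g)$, choose a uniform $y$ and use $\psi(g)=\vf(y)^{-1}\vf(yg)$. Both $y$ and $yg$ satisfy the inequality with probability at least $0.8$.
\end{proof}

\section{The decoder}\label{sec:decoder}

We keep the notation $\vf=h\psi$ and Assumption~\ref{ass}.

\subsection{A generating set that ignores central errors}

Let $e=(\mu-1)!$. The elements $[g_i,g_j]$ and $g_i^e$ generate $G$ as a normal subgroup, since the quotient is $\mu$-perfect and abelian of exponent dividing $e$. We compute their normal closure in the usual way (cf.~\cite[Section~2.4]{Ser03}). Let $K$ be the subgroup generated so far, and adjoin $u^x$ for uniform $u\in K$ and $x\in G$. If $K$ is not normal, it grows with probability at least $1/4$. So after $O(r)$ steps we have a generating set $\mathcal Y$ of $G$, with probability at least $0.99$.

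Each element of $\mathcal Y$ is given by a straight-line program $w(g_1,\dots,g_s)$, where the word $w$ is a product of commutators and $e$-th powers. Suppose $h_i=z_i\psi(g_i)$, where the $z_i$ lie in an abelian subgroup of order less than $\mu$ that centralizes $\psi(G)$. Then $w(z_1,\dots,z_s)=1$, and so
\begin{equation}\label{eq:words}
w(h_1,\dots,h_s)=\psi\bigl(w(g_1,\dots,g_s)\bigr).
\end{equation}
We compute $\mathcal Y$ once, before anything else.

\subsection{One trial}

Put $\sigma=\eps/(4\mu)$, $J=1+\mu\lceil\ln(10\mu)\rceil$ and $\eta=\sigma^2/(100J(s+1))$. Let $t$ be given by Proposition~\ref{prop:sampler} for this $\eta$. Write $g_0=1$.

\paragraph{Algorithm}
\begin{enumerate}
\item Run the preprocessing of Proposition~\ref{prop:guess}.
\item Choose uniform $x_1,\dots,x_t\in G$ and guess each $\psi(x_i)$. Let $S=\langle x_1,\dots,x_t\rangle$.
\item Cut $[1/\mu,1/\mu+\eps]$ into $2\mu$ equal intervals. Let $\theta$ be the midpoint of a random one.
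\item Choose uniform $y_1,\dots,y_J\in G$. For each point $y=y_jg_i$ with $1\le j\le J$ and $0\le i\le s$, evaluate $f(yu)\psi(u)^{-1}$ at $\lceil1/\eta\rceil$ uniform elements $u\in S$. Let $L_y$ be the set of values that occur with frequency more than $\theta$.
\item For $0\le i\le s$, compute $\Psi_i=\{a\in H:L_{y_j}a=L_{y_jg_i}\text{ for all }j\}$ by testing the elements of $L_{y_1}^{-1}L_{y_1g_i}$.
\item For $1\le i\le s$, choose $h_i\in\Psi_i$ that centralizes $\Psi_0$. Compute $\psi$ on $\mathcal Y$ by~\eqref{eq:words}.
\item Sample a uniform $g\in\langle\mathcal Y\rangle$. Output $f(g)\psi(g)^{-1}$, together with the values of $\psi$ on $\mathcal Y$.
\end{enumerate}
The trial is abandoned if some $L_y$ is empty or some $h_i$ does not exist. Each $L_y$ has fewer than $\mu$ elements, so a trial always costs $\poly(r/\eps)$.

\begin{proposition}\label{prop:trial}
If $\mathcal Y$ generates $G$, then a trial outputs $\vf$ with probability $(\eps/r)^{O(1)}$.
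\end{proposition}
\begin{proof}
Assume the preprocessing succeeds. Whatever the $x_i$ are, the guesses in Step~2 are all right with probability at least $\mu^{-O(t)}=(\eps/r)^{O(1)}$. So it suffices to show that, when the true values $\psi(x_i)$ are used, Steps~3--6 succeed with constant probability over the $x_i$ and the later choices. Step~7 then outputs $h$ with probability at least $\eps$.

Let $\err(x)=f(x)\psi(x)^{-1}$. Let $p$ be the distribution of $\err$ on $G$, and $p_y$ its distribution on $yS$. Then $p(h)\ge1/\mu+\eps$, and fewer than $\mu$ values of $p$ exceed $1/\mu$. So with probability at least $1/2$, we have $|p(a)-\theta|\ge\sigma$ for all $a\in H$. Put $L=\{a:p(a)>\theta\}$, so that $1\le|L|<\mu$.

Apply Proposition~\ref{prop:sampler} to the function $v(x)=(1_{\err(x)=a}-p(a))_{a\in\err(G)}$, which has norm at most $1$. It gives $\EE_{S,y}\|p_y-p\|_2^2\le\eta$. The empirical distribution of $\lceil1/\eta\rceil$ samples from $p_y$ also has expected squared $\ell_2$-error at most $\eta$. Each point $y_jg_i$ is uniform and independent of $S$. By Markov's inequality and a union bound, with probability at least $0.92$ both errors are less than $\sigma/2$ at all these points. Now $f(yu)\psi(u)^{-1}=\err(yu)\psi(y)$. So if $\theta$ is as above, then
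\[L_y=L\psi(y)\qquad\text{for all }y=y_jg_i.\]

Let $Z=\{z\in H:Lz=L\}$. This subgroup acts freely on $L$, so $|Z|<\mu$. The last display shows that
\[\Psi_i=Z^*\psi(g_i),\qquad\text{where }Z^*=\bigcap_j\psi(y_j)^{-1}Z\psi(y_j).\]
In particular $\Psi_0=Z^*$.

We claim that $Z^*$ centralizes $\psi(G)$ with probability at least $0.9$. Fix $y_1$, and let $z\in\psi(y_1)^{-1}Z\psi(y_1)$ be an element that does not centralize $\psi(G)$. Since $G$ is $\mu$-perfect, $z$ has at least $\mu$ conjugates under $\psi(G)$. For each $j\ge2$, the probability that $\psi(y_j)z\psi(y_j)^{-1}\in Z$ is therefore at most $1-1/\mu$. A union bound over $z$ gives failure probability at most $\mu(1-1/\mu)^{J-1}\le0.1$.

All these events hold together with probability at least $0.3$. Then $\psi(g_i)$ is a valid choice for $h_i$. Every valid choice has the form $z_i\psi(g_i)$ with $z_i$ in the center of $Z^*$. So~\eqref{eq:words} applies, and Step~6 computes $\psi$ correctly on $\mathcal Y$.
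\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Run $(r/\eps)^{O(1)}$ independent trials. By Proposition~\ref{prop:trial}, Theorem~\ref{thm:list} and a union bound, all the required codewords are output with probability at least $0.9$.

Now let $G$ be a permutation group, and return to the original $\rho$ and $\eps$. By Fact~\ref{f:pres}, we can discard the entries that do not define homomorphisms. Estimate the agreement of each remaining entry to within $\eps/4$ by sampling, and keep those whose estimate is at least $\rho-\eps/4$. All entries use the same set $\mathcal Y$, so duplicates can be removed by comparison.
\end{proof}

\section{The threshold and the minimum distance}\label{sec:codomains}

\begin{proof}[Proof of Corollary~\ref{cor:sym}]
If $m<\mu(G)$, all codewords are constant, and it suffices to find the frequent values of $f$.

Let $m>\mu(G)$, and choose $M<G$ of index $\mu(G)$. Let $\psi:G\to S_m$ be the action on the cosets of $M$, with the other points fixed, labeled so that $M$ is the stabilizer of $1$. For $\mu(G)<j\le m$, the conjugate of $\psi$ by the transposition $(1\ j)$ agrees with $\psi$ exactly on $M$. Hence $\Lambda_{G,S_m}=\lambda(G)$, and Theorems~\ref{thm:main} and~\ref{thm:list} apply.
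\end{proof}

The same argument gives $\Lambda_{G,H}=\lambda(G)$ whenever $H$ contains $S_{\mu(G)+1}$.

\begin{remark}[The threshold is sharp for every $G$]
In the proof above, $\psi$ has agreement $\lambda(G)$ with $m-\mu(G)$ distinct codewords. So the list size at agreement $\lambda(G)$ is unbounded as $H$ varies. Moreover, let $f$ equal $\psi$ on $M$ and $1$ elsewhere. Then $\agr(f,\psi)\ge\lambda(G)$, but the values of $f$ generate only $\psi(M)\neq\psi(G)$. No decoder that builds its output from values of $f$ can find $\psi$. This is where homomorphism extension becomes necessary.
\end{remark}

\begin{remark}[Irrelevant kernels]
Let $G$ be a permutation group. Suppose we are given a proper normal subgroup $N$ that lies in the kernel of every homomorphism $G\to H$. Then $\lambda(G)$ may be replaced by $\lambda(G/N)$ in both theorems, by the averaging argument of~\cite{BBW18}.

Indeed, represent each $x\in G/N$ by its lexicographically first element $\hat x$ (see \cite[Section~9]{Wuu18}). For $z\in N$ put $f_z(x)=f(\hat xz)$. If $\agr(f,\vf)\ge\rho$, then $\agr(f_z,\vf)\ge\rho-\eps/2$ for at least an $\eps/2$ fraction of all $z$. So it suffices to decode $f_z$ for $\poly(1/\eps)$ random $z$.

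When $G$ is solvable and $H$ is finite, let $N$ be generated by the elements of order coprime to $|H|$. If $N\neq G$, then $\mu(G/N)$ is the least prime $p$ dividing $|H|$ such that $G$ maps onto $\mathbb Z_p$. Hence $\lambda(G/N)=\Lambda_{G,H}$, and we obtain the radii of \cite{DGKS08,GS14,BBW18} for abelian and supersolvable domains.
\end{remark}

\section{Background: finite groups and their algorithms}\label{sec:background}

We list the results quoted above.

\subsection{Group theory}

\begin{fact}[Pyber; see \cite{Lub02,LPS07}]\label{f:pyber}
There is a constant $b\ge1$ such that every finite group has at most $n^b$ core-free maximal subgroups of index $n$.
\end{fact}

\begin{fact}[\cite{DL95}]\label{f:three}
Every finite almost simple group is generated by three elements, and every finite simple group by two.
\end{fact}

\begin{fact}[Nikolov--Pyber \cite{NP11}]\label{f:np}
For an absolute constant $c_0$, every finite subgroup of $GL_k(\mathbb C)$ has a permutation representation of degree at most $c_0k^2$ with abelian kernel.
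\end{fact}

\begin{fact}[O'Nan--Scott; see {\cite[Theorem~4.1A]{DM96}}]\label{f:ons}
A finite primitive group is affine, or has socle $T^m$ with $T$ nonabelian simple. In the second case one of the following holds: $m=1$ and the group is almost simple; it has diagonal type, with $m\ge2$ and degree $|T|^{m-1}$; it lies in a wreath product in product action on at least two coordinates; or $m\ge6$ and the socle is regular.
\end{fact}

\begin{fact}[Jordan--Liebeck; see {\cite[Theorem~5.2A]{DM96}}]\label{f:jl}
For $n\ge10$, every proper subgroup of $A_n$ of index less than $\binom n2$ is a point stabilizer.
\end{fact}

\begin{fact}[\cite{PS16}; see also \cite{BGT11}]\label{f:product}
Let $B$ generate a finite simple group $T$ of Lie type. Then $B^3=T$ or $|B^3|\ge c'|B|^{1+\alpha}$, where $c',\alpha>0$ depend only on the rank.
\end{fact}

We also used that a Sylow subgroup of such a group, in the defining characteristic, has order at least $|T|^{1/3}$. This is read off from the order formulas in~\cite{KL90}.

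\begin{fact}\label{f:classical}
There is a constant $n_0$ such that every simple classical group $T$ over $\mathbb F_q$ of dimension $n\ge n_0$ has the following properties: $|T|>q^{12n}$; $\mu(T)\le q^{2n}$; and every maximal subgroup of order more than $|T|^{2/3}$ has a $q^{n/6}$-perfect composition factor.
\end{fact}

The first two statements follow from the order formulas and the action on $1$-spaces. For the third, Aschbacher's theorem and the order bounds in~\cite{Lie85,KL90} show that such a subgroup is a subspace stabilizer, or $O^\pm_n(q)<Sp_n(q)$ with $q$ even. (See \cite[Section~4]{AB15} for the full list down to order $|T|^{1/3}$.) Each of these has a classical composition factor of dimension $m\ge n/3$ over $\mathbb F_q$ or $\mathbb F_{q^2}$. For large $m$, its minimal degree is at least $q^{m/2}$ by \cite[Table~5.2.A]{KL90}.

\subsection{Algorithms}

\begin{fact}[Babai \cite{Bab91}]\label{f:babai}
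Given $d$ generators of a black-box group of order at most $2^r$, one can produce an element whose distribution is within $\zeta$ of uniform in total variation, at cost $\poly(d,r,\log(1/\zeta))$. The element comes with a straight-line program in the generators.
\end{fact}

\begin{fact}[See \cite{Ser03} and {\cite[Sections~8.2--8.3]{Wuu18}}]\label{f:pres}
Given generators of a permutation group, one can compute in polynomial time a presentation on those generators, with relators given by straight-line programs. Hence one can test whether a map from the generators to a black-box group extends to a homomorphism.
\end{fact}

\begin{thebibliography}{DGKS08}
\small
\bibitem[AB15]{AB15} S.~H. Alavi and T.~C. Burness. Large subgroups of simple groups. \emph{J. Algebra}, 421:187--233, 2015.

\bibitem[Bab91]{Bab91} L.~Babai. Local expansion of vertex-transitive graphs and random generation in finite groups. In \emph{STOC}, pages 164--174, 1991.

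\bibitem[BBW18]{BBW18} L.~Babai, T.~Black, and A.~Wuu. List-decoding homomorphism codes with arbitrary codomains. In \emph{APPROX-RANDOM}, 29:1--29:18, 2018. arXiv:1806.02969.

\bibitem[BGT11]{BGT11} E.~Breuillard, B.~Green, and T.~Tao. Approximate subgroups of linear groups. \emph{Geom. Funct. Anal.}, 21:774--819, 2011.

\bibitem[DGKS08]{DGKS08} I.~Dinur, E.~Grigorescu, S.~Kopparty, and M.~Sudan. Decodability of group homomorphisms beyond the Johnson bound. In \emph{STOC}, pages 275--284, 2008.

\bibitem[DL95]{DL95} F.~Dalla Volta and A.~Lucchini. Generation of almost simple groups. \emph{J. Algebra}, 178:194--223, 1995.

\bibitem[DM96]{DM96} J.~D. Dixon and B.~Mortimer. \emph{Permutation Groups}. Springer, 1996.

\bibitem[GKS06]{GKS06} E.~Grigorescu, S.~Kopparty, and M.~Sudan. Local decoding and testing for homomorphisms. In \emph{APPROX-RANDOM}, pages 375--385, 2006.

\bibitem[GL89]{GL89} O.~Goldreich and L.~A. Levin. A hard-core predicate for all one-way functions. In \emph{STOC}, pages 25--32, 1989.

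\bibitem[Gol01]{Gol01} O.~Goldreich. \emph{Foundations of Cryptography: Basic Tools}. Cambridge University Press, 2001.

\bibitem[GS14]{GS14} A.~Guo and M.~Sudan. List decoding group homomorphisms between supersolvable groups. In \emph{APPROX-RANDOM}, pages 737--747, 2014.

\bibitem[KL90]{KL90} P.~Kleidman and M.~Liebeck. \emph{The Subgroup Structure of the Finite Classical Groups}. Cambridge University Press, 1990.

\bibitem[Lie85]{Lie85} M.~W. Liebeck. On the orders of maximal subgroups of the finite classical groups. \emph{Proc. London Math. Soc.}, 50:426--446, 1985.

\bibitem[LPS07]{LPS07} M.~W. Liebeck, L.~Pyber, and A.~Shalev. On a conjecture of G.~E. Wall. \emph{J. Algebra}, 317:184--197, 2007.

\bibitem[Lub02]{Lub02} A.~Lubotzky. The expected number of random elements to generate a finite group. \emph{J. Algebra}, 257:452--459, 2002.

\bibitem[NP11]{NP11} N.~Nikolov and L.~Pyber. Product decompositions of quasirandom groups and a Jordan type theorem. \emph{J. Eur. Math. Soc.}, 13:1063--1077, 2011.

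\bibitem[PS16]{PS16} L.~Pyber and E.~Szab\'o. Growth in finite simple groups of Lie type. \emph{J. Amer. Math. Soc.}, 29:95--146, 2016.

\bibitem[Ser03]{Ser03} \'A.~Seress. \emph{Permutation Group Algorithms}. Cambridge University Press, 2003.

\bibitem[Wuu18]{Wuu18} A.~Wuu. Homomorphism extension. arXiv:1802.08656, 2018.
\end{thebibliography}
\end{document}
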